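\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dF}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\veps}{\varepsilon}

\title{Random Cayley graphs of simple groups of bounded rank\\ are nearly Ramanujan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
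Friedman's second eigenvalue theorem is expected to hold for random Cayley graphs of groups such as $\SL_2(\dF_p)$. We prove this up to an additive error which vanishes as the degree grows. Fix an even integer $d$, and let $G$ be a finite simple or quasisimple group of Lie type of bounded rank. With probability tending to one as $|G|\to\infty$, all non-trivial eigenvalues of a random $d$-regular Cayley graph of $G$ have absolute value at most $2\sqrt{d-1}+O(\log d/\sqrt d)$. We prove a similar statement for random $G$-lifts of any finite graph. The proof resamples the generators one at a time and uses no product theorem.
\end{abstract}

\section{Introduction}

Let $G$ be a finite group of order $n$, let $g_1,\ldots,g_r\in G$ and set $d=2r$. The Cayley graph of these elements is the $d$-regular multigraph on $G$ in which $x$ is joined to $xg_s$ for each $s$. We write
$$
\mu_n\leq\cdots\leq\mu_2\leq\mu_1=d
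$$
for the eigenvalues of its adjacency matrix. When $g_1,\ldots,g_r$ are independent and uniform, we speak of a \emph{random $d$-regular Cayley graph} of $G$.

For fixed $d$, the Alon--Boppana bound \cite{Alon} gives $\mu_2\geq 2\sqrt{d-1}-o(1)$. Friedman \cite{Fr} proved that a uniformly sampled $d$-regular graph satisfies the matching bound $\mu_2\vee|\mu_n|\leq 2\sqrt{d-1}+o(1)$. Bordenave \cite{Bo} found a shorter proof, which is the starting point of this paper. The theorem has since been extended to arbitrary polynomials in random permutation matrices \cite{BC,CGTV} and to their action on long tuples \cite{Ca}, and it has been refined to edge universality \cite{HMY}.

These results concern graphs on $n$ vertices which depend on far more than $\log n$ random bits. A random Cayley graph depends on only $r\log_2 n$ bits. It is nevertheless expected to obey the same bound when $G$ is a large non-abelian simple group, see the surveys \cite{Ma,vH}. For $\SL_2(\dF_p)$, this is supported by the computations of Lafferty and Rockmore \cite{LR} and of Rivin and Sardari \cite{RS}. The latter authors also bound the number of eigenvalues beyond $2\sqrt{d-1}$.

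Much less is known about the second eigenvalue itself. Bourgain and Gamburd \cite{BG} proved for $\SL_2(\dF_p)$ that $\mu_2\leq(1-\veps)d$ with high probability, for some small $\veps>0$. Breuillard, Green, Guralnick and Tao \cite{BGGT} extended this to simple groups of Lie type of bounded rank, see also \cite{BB}. Matrix concentration inequalities give better constants, but they require $d\gg\log n$ \cite{AR}, and they reach $(2+o(1))\sqrt d$ when $d$ exceeds a power of $\log n$ \cite{BvH}. We know of no earlier bound of order $\sqrt d$ for $d$ fixed and $n\to\infty$.

For $R\geq1$, let $\cG_R$ be the class of finite perfect groups $G$ such that $G/Z(G)$ is a simple group of Lie type whose ambient algebraic group has rank at most $R$. Twisted groups, including those of Suzuki and Ree, are allowed. For example, $\cG_1$ contains $\SL_2(\dF_q)$ and $\mathrm{PSL}_2(\dF_q)$ for $q\geq4$.

\begin{theorem}\label{th:main}
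For every $R\geq1$ there exists $c>0$ such that the following holds for every even integer $d\geq4$. The eigenvalues of a random $d$-regular Cayley graph of $G\in\cG_R$ satisfy
$$
\lim_{|G|\to\infty}\dP\left(\mu_2\vee|\mu_n|\geq 2\sqrt{d-1}+c\,\frac{\log d}{\sqrt d}\right)=0 .
$$
\end{theorem}

Thus, for any $\veps>0$, Friedman's bound $2\sqrt{d-1}+\veps$ holds for these Cayley graphs in every even degree $d\geq d_0(\veps,R)$. It then holds simultaneously for all their Schreier graphs, for instance for the graph defined by $r$ random elements of $\mathrm{PSL}_2(\dF_q)$ on the projective line. For comparison, the additive errors obtained for random regular graphs in \cite{Fr91}, \cite{Pu} and \cite{FP} are of order $\log d$, $1$ and $1/\sqrt d$ respectively.

Even the existence of arbitrarily large Cayley graphs with $\mu_2\vee|\mu_n|\leq2\sqrt{d-1}+\veps$ in every large even degree appears to be new. The arithmetic constructions \cite{LPS,Mo} require $d-1$ to be a prime power, and for other degrees they lead to $(2+o(1))\sqrt d$, see \cite{Alon21}.

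Theorem \ref{th:main} does not settle the full conjecture. The error term does not tend to $0$ with $n$, the statement is empty for small $d$, and $c$ depends on the rank. Remark \ref{rk:limit} explains why our argument leaves an error term.

The theorem is proved in Section \ref{sec:proof}. The method also applies to random normal coverings of a fixed graph, and it yields nearly Ramanujan graphs of every degree $d\geq3$ with a bounded number of vertex orbits. These results are stated in Section \ref{sec:lifts} and proved in Section \ref{sec:prooflifts}.

\paragraph{Notation.}
We set $[r]=\{1,\ldots,r\}$, $a\vee b=\max(a,b)$ and $a_+=a\vee0$. All representations are unitary, and $\widehat G$ is the set of \emph{non-trivial} irreducible representations of $G$, up to equivalence. The operator norm is $\|\cdot\|$. For a square matrix $X$, $\tau(X)$ is its trace divided by its size, and $\|X\|_2^2=\tau(X^*X)$. The rank bound $R$ is fixed throughout, $G$ belongs to $\cG_R$, and $n=|G|$ is assumed large. An event holds \emph{w.h.p.}\ if its probability tends to $1$ as $n\to\infty$, uniformly over such $G$. The letter $C$ denotes constants which do not depend on $G$.

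\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

\subsection{Overview of the proof}

Let $E$ be a finite alphabet; for Theorem \ref{th:main}, $E=[r]$. Let $g=(g_s)_{s\in E}$ be independent and uniform in $G$. For $I\subset E$, let $F_I$ be the free group on $I$ and set $g_I=(g_s)_{s\in I}$. A word $w\in F_E$ has a value $w(g)\in G$, so each $\pi\in\widehat G$ gives a random representation $\pi_g(w)=\pi(w(g))$ of $F_E$. By decomposing the regular representation of $G$, we get
\begin{equation}\label{eq:PW}
\mu_2\vee|\mu_n|=\max_{\pi\in\widehat G}\|\pi_g(A_E)\|,\qquad\hbox{where}\quad A_I=\sum_{s\in I}(s+s^{-1}).
\end{equation}

The trace of $\pi_g(A_E)^L$ is easy to estimate when $L$ is a small multiple of $\log n$. This shows that the proportion of eigenvalues at a fixed distance above $2\sqrt{d-1}$ is $O(n^{-\alpha})$ for a small $\alpha>0$. It is a density estimate of the kind found in \cite{SX,RS}. To exclude these outliers, we must bring their proportion below $1/\dim\pi$. The proofs of Friedman's theorem do this with much longer walks, which we cannot control here.

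Instead, we improve the density estimate step by step. Let $I=E\setminus\{s\}$, and let $P$ be the projection on the outliers of $\pi_g(A_I)$. It is independent of $g_s$, so Schur's lemma gives
$$
\dE\bigl[\,\|P\pi(g_s)P\|_2^2\bigm|g_I\bigr]=\tau(P)^2 .
$$
A similar bound holds when $g_s$ is replaced by any fixed word which involves $s$. Hence, if we neglect subspaces of relative dimension $\tau(P)^2$, the translates of the range of $P$ by the cosets of $F_I$ are orthogonal. On their span, the representation is induced from $F_I$, so it is controlled by the same problem with fewer generators. On the orthogonal complement, $A_I$ has no outliers.

We do this for each $s$. What remains is a subspace on which none of the $A_{E\setminus\{s\}}$ has outliers. There we use
$$
A_E=\frac1{r-1}\sum_{s\in E}A_{E\setminus\{s\}},
$$
which loses $O(1/\sqrt d)$ in the norm. For this price, the exponent $\alpha$ has doubled. After $O(\log d)$ steps no outlier is left. The doubling plays the role of the flattening lemma of \cite{BG}, but it nearly preserves the position of the spectral edge.

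The facts that we need about $G$ are collected in \S\ref{subsec:words}, and the resampling estimate is proved in \S\ref{subsec:resample}. To neglect small subspaces rigorously, we define in \S\ref{subsec:ideals} some ideals in the $C^*$-algebra of the free group. The decomposition just described becomes exact in any representation which vanishes on these ideals (\S\ref{subsec:split}). The rest of the argument is deterministic (\S\ref{subsec:norm}), and we conclude in \S\ref{subsec:end}.

\subsection{Word maps on groups of Lie type}\label{subsec:words}

The order of $Z(G)$ is bounded in terms of $R$. We view $\bar G=G/Z(G)$ as a subgroup of its ambient adjoint simple algebraic group $\bG$, and we set $D=\dim\bG$. A family of closed subvarieties of $\bG^k$ has \emph{bounded complexity} if they are defined by a bounded number of equations of bounded degree in the entries of the adjoint representation. We use five known results, in which $\kappa>0$ depends only on $R$.

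\begin{enumerate}[(F1)]
\item (Landazuri--Seitz \cite{LS}.) Every $\pi\in\widehat G$ has dimension at least $n^\kappa$.
\item (Gluck \cite{Gl}.) If $\pi\in\widehat G$ and $h\in G\setminus Z(G)$, then $|\tau(\pi(h))|\leq n^{-\kappa}$.
\item (\cite[Section 4]{GHSSV}; see also the Schwartz--Zippel estimate of \cite{BGGT} for twisted groups.) If $w\in F_E\setminus\{1\}$ has length $\ell$, then $\dP(w(g)\in Z(G))\leq(2\ell)^Cn^{-\kappa}$, where $C$ depends only on $R$ and $|E|$.
\item (Larsen--Pink \cite[Sections 3--4]{LP}.) For fixed $k$, a closed subvariety $X\subset\bG^k$ of bounded complexity satisfies $|X\cap\bar G^k|\leq C|\bar G|^{\dim X/D}$.
\item (\cite{BGGT0} and \cite[Section 2]{BGGT}.) Over an uncountable algebraically closed field, $\bG$ contains, for each $k\geq2$, a free subgroup of rank $k$ in which any two non-commuting elements generate a Zariski dense subgroup of $\bG$.
\end{enumerate}

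The next lemma says that a word which involves $s$ remains well spread when the other generators are frozen. It is important that the exponent does not depend on the word.

\begin{lemma}\label{le:mix}
There exists $0<\delta\leq\min(\kappa/3,1/2)$, depending only on $R$, with the following property. For any $I\subset E$, $s\in E\setminus I$ and $w\in F_{I\cup\{s\}}\setminus F_I$, w.h.p.
\begin{equation}\label{eq:mix}
\max_{\pi\in\widehat G}\bigl\|\dE[\pi_g(w)\mid g_I]\bigr\|\leq n^{-3\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Write $w=w(a,s)$, where $a$ stands for the letters of $I$. Take new letters $h=(h_1,\ldots,h_{2D})$ and set
$$
u_i=w(a,h_{2i-1})^{-1}w(a,h_{2i}),\qquad W(a,h)=u_1u_2\cdots u_D .
$$

\emph{Step 1: the map $W$ is dominant in $h$.} Since $w\notin F_I$, the words $u_i$ are non-trivial. If $u_1$ and $u_2$ commuted, we would have $u_1^i=u_2^j$ with $i,j\neq0$. Substituting $h_4=h_3$ would give $u_1^i=1$, which is false. By (F5), there is thus a value of $a$ in $\bG^I$, over a large field, such that
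$$
Y=\{w(a,x)^{-1}w(a,y):x,y\in\bG\}
$$
generates a dense subgroup. The set $Y$ is irreducible and symmetric, and it contains $1$. The closures of the product sets $Y^i$, $i\geq0$, form an increasing sequence of irreducible varieties. If two consecutive terms are equal, they are stable under multiplication by $Y$, hence equal to $\bG$. So the dimension increases until it reaches $D$, and $Y^D$ is dense. For this value of $a$, the map $W(a,\cdot):\bG^{2D}\to\bG$ is dominant, and it has a non-empty fiber of dimension $e=(2D-1)D$.

\emph{Step 2: counting points.} Let $X\subset\bG^I\times\bG^{2D}$ be the set of points at which the fiber of $(a,h)\mapsto(a,W(a,h))$ has local dimension larger than $e$. By Chevalley's semicontinuity theorem, applied to the split form of $\bG$ over $\mathbb Z$, the set $X$ is closed and defined by equations which do not depend on the field. By Step 1, it is a proper subvariety.

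Now let $h$ be uniform in $G^{2D}$ and independent of $g$. Write the conditional law of $W(g_I,h)$ given $g_I$ as $\nu'+\nu''$, where $\nu''$ is the contribution of those $(g_I,h)$ which lie in $X$ modulo the center. By (F4),
$$
\dE\,\nu''(G)\leq Cn^{-1/D}.
$$
In any fiber, the points outside $X$ lie on components of dimension at most $e$, and the union of these components has bounded complexity. By (F4) again, $\nu'(x)\leq Cn^{2D-1}/n^{2D}=C/n$ for all $x\in G$. The Plancherel formula and (F1) give, for $\pi\in\widehat G$,
$$
\Bigl\|\sum_x\nu'(x)\pi(x)\Bigr\|^2\leq\frac n{\dim\pi}\sum_x\nu'(x)^2\leq Cn^{-\kappa}.
$$

\emph{Step 3: conclusion.} If $T=\dE[\pi_g(w)\mid g_I]$, then $(T^*T)^D=\dE[\pi(W(g_I,h))\mid g_I]$. Hence $\|T\|^{2D}\leq Cn^{-\kappa/2}+\nu''(G)$ for all $\pi\in\widehat G$. By Markov's inequality, $\nu''(G)\leq n^{-1/(2D)}$ w.h.p. The lemma follows, since $D$ is bounded in terms of $R$.
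\end{proof}

\subsection{Resampling one generator}\label{subsec:resample}

We fix $\delta$ as in Lemma \ref{le:mix}. The following estimate is a matrix form of the usual second moment bound for quasirandom groups \cite{Go}.

\begin{lemma}\label{le:square}
Let $h$ be a random element of $G$ such that $\|\dE\pi'(h)\|\leq n^{-3\delta}$ for all $\pi'\in\widehat G$. Let $\pi\in\widehat G$, and let $X,Y$ be deterministic matrices of size $\dim\pi$ with $\|X\|\vee\|Y\|\leq1$ and $\|X\|_2^2\vee\|Y\|_2^2\leq t$. Then
$$
\dP\left(\|X\pi(h)Y\|_2^2>t^2+n^{-\delta}t\right)\leq2n^{-\delta}.
$$
\end{lemma}

\begin{proof}
Set $P=X^*X-\|X\|_2^2$ and $Q=YY^*-\|Y\|_2^2$. These matrices have trace zero, and $\|P\|_2^2\vee\|Q\|_2^2\leq t$. We have
$$
\|X\pi(h)Y\|_2^2=\|X\|_2^2\|Y\|_2^2+f(h),\qquad f(h)=\tau\bigl(P\pi(h)Q\pi(h)^*\bigr).
$$
The function $f$ is a matrix coefficient of the conjugation representation $\beta$ on matrices of trace zero. By Schur's lemma, $\beta$ has no invariant vector. The orthogonality relations and (F1) then show that the uniform average of $|f|^2$ on $G$ is at most $n^{-\kappa}\|P\|_2^2\|Q\|_2^2$.

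Next, $|f|^2$ is a matrix coefficient of $\beta\otimes\bar\beta$ for two vectors of norms $\|P\|_2^2$ and $\|Q\|_2^2$. The invariant part of this representation contributes the uniform average to $\dE|f(h)|^2$. By assumption, its complement contributes at most $n^{-3\delta}t^2$. Hence $\dE|f(h)|^2\leq2n^{-3\delta}t^2$, and we apply Markov's inequality.
\end{proof}

We now define the events on which we shall work. In view of Section \ref{sec:prooflifts}, we allow some parameters. Let $\Delta\geq2$, and let $\cW$ be a set of non-trivial cyclically reduced words which contains at most $C\Delta^\ell$ words of each length $\ell$. Let $L$ be the largest even integer such that
\begin{equation}\label{eq:L}
\Delta^L\leq n^{\delta/2}.
\end{equation}
Given a sequence $\ell_n\to\infty$ and $J\subset E$, let $\Omega_J$ be the event that
\begin{enumerate}[-]
\item $w(g)\notin Z(G)$ for every $w\in\cW\cap F_J$ of length at most $L$;
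\item \eqref{eq:mix} holds for every $I\subset J$, $s\in J\setminus I$ and $w\in F_{I\cup\{s\}}\setminus F_I$ of length at most $\ell_n$.
\end{enumerate}
The event $\Omega_J$ depends only on $g_J$, and $\Omega_J\subset\Omega_I$ if $I\subset J$. By (F3) and Lemma \ref{le:mix}, $\Omega_E$ holds w.h.p.\ if $\ell_n$ grows slowly enough. We fix such a sequence.

\subsection{Ideals of negligible elements}\label{subsec:ideals}

Let $C^*(F_I)$ be the full $C^*$-algebra of $F_I$. It is the completion of the group algebra for the supremum of the norms in all representations, and every representation of $F_I$ extends to it. If $I\subset J$, then $C^*(F_I)\subset C^*(F_J)$. For $x\in C^*(F_I)$ and $\pi\in\widehat G$, the random variable
$$
t_\pi(x)=\|\pi_g(x)\|_2^2
$$
depends only on $g_I$. We fix a last parameter $0<\alpha\leq\delta$ and set
$$
\alpha_1=\alpha,\qquad\alpha_{j+1}=\alpha_j+\min(\alpha_j,\delta).
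$$
Lemma \ref{le:square} improves a density $n^{-\alpha_j}$ to $n^{-\alpha_{j+1}}$, but it fails with probability of order $n^{-\delta}$. This is too large for a union bound over $\widehat G$. The next definition therefore records the probability of each possible number of failures.

\begin{definition}\label{def:ideal}
For $I\subset E$ and $m\geq1$, let $\cJ_m(I)$ be the set of $x\in C^*(F_I)$ for which there exists $C$ such that, for all $G\in\cG_R$ with $n\geq C$ and all $\pi\in\widehat G$,
\begin{align}
&t_\pi(x)\leq Cn^{-\alpha_1}\quad\hbox{on }\Omega_I,\label{eq:J1}\\
&\dP\bigl(\Omega_I\cap\{t_\pi(x)>Cn^{-\alpha_j}\}\bigr)\leq Cn^{-(m-j)\delta}\quad\hbox{for all }j\in[m].\label{eq:J2}
\end{align}
A representation of $F_I$, of any dimension, is \emph{$m$-admissible} if it vanishes on $\cJ_m(I)$.
\end{definition}

Condition \eqref{eq:J2} is trivial for $j=m$, and it follows from \eqref{eq:J1} for $j=1$. Since $\|X^*\|_2=\|X\|_2$ and $\|UXV\|_2\leq\|U\|\|X\|_2\|V\|$, the set $\cJ_m(I)$ is a self-adjoint two-sided ideal of $C^*(F_I)$, not necessarily closed. If $I\subset J$, then $\cJ_m(I)\subset\cJ_m(J)$. Thus $m$-admissibility passes to subrepresentations, and to restrictions from $F_J$ to $F_I$.

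\begin{proposition}\label{prop:ideal}
Let $s\in J\subset E$ and $I=J\setminus\{s\}$. If $x,y\in\cJ_m(I)$ and $w\in F_J\setminus F_I$, then $xwy\in\cJ_{m+1}(J)$.
\end{proposition}

\begin{proof}
We may assume that $\|x\|\vee\|y\|\leq1$, that the same constant $C\geq1$ serves for $x$ and $y$, and that $\ell_n$ exceeds the length of $w$. Set $t=t_\pi(x)\vee t_\pi(y)$. We always have $t_\pi(xwy)\leq t$, which gives \eqref{eq:J1}.

It remains to check \eqref{eq:J2}, with $m+1$ in place of $m$, for $2\leq j\leq m$. For $i\in[m]$, the event $B_i=\Omega_I\cap\{t>Cn^{-\alpha_i}\}$ depends only on $g_I$, and $\dP(B_i)\leq2Cn^{-(m-i)\delta}$. Consider
$$
B=\Omega_J\cap\{t_\pi(xwy)>2C^2n^{-\alpha_j}\}.
$$
On $B$, the event $B_j$ occurs and \eqref{eq:mix} holds for $w$. On $B_j\setminus B_{j-1}$, we have
$$
t^2+n^{-\delta}t\leq C^2n^{-2\alpha_{j-1}}+Cn^{-\alpha_{j-1}-\delta}\leq2C^2n^{-\alpha_j}.
$$
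We condition on $g_I$ and, when \eqref{eq:mix} holds, we apply Lemma \ref{le:square} to $h=w(g)$. This gives
$$
\dP(B)\leq\dP(B_{j-1})+2n^{-\delta}\dP(B_j)\leq6Cn^{-(m+1-j)\delta},
$$
as required.
\end{proof}

Let $j_0$ be the first index with $\alpha_{j_0}\geq1$. Since $\alpha_j$ doubles until it exceeds $\delta$ and then grows by $\delta$ at each step,
\begin{equation}\label{eq:M}
M:=j_0+\lceil2/\delta\rceil\leq c_0\log(1/\alpha),
\end{equation}
where $c_0$ depends only on $R$. The next lemma reduces our problem to a bound for $M$-admissible representations. Representations are applied to matrices entry by entry.

\begin{lemma}\label{le:transfer}
Let $A$ be a self-adjoint $k\times k$ matrix over $C^*(F_E)$, and let $b\geq0$. Assume that $\|\theta(A)\|\leq b$ for every $M$-admissible representation $\theta$ of $F_E$. Then, for any $\veps>0$, w.h.p.\ $\max_{\pi\in\widehat G}\|\pi_g(A)\|\leq b+\veps$.
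\end{lemma}

\begin{proof}
Let $x=(|A|-b)_+$. A faithful representation of the quotient of $C^*(F_E)$ by the closure of $\cJ_M(E)$ is $M$-admissible, so it vanishes on $x$. The entries of $x$ thus lie in this closure, and there is a matrix $y$ over $\cJ_M(E)$ with $\|x-y\|\leq\veps/2$.

If $\|\pi_g(A)\|>b+\veps$, then $\|\pi_g(y)\|\geq\veps/2$, so some entry satisfies $\|\pi_g(y_{uv})\|\geq\veps/(2k)$. As $\dim\pi\leq\sqrt n$, this forces $t_\pi(y_{uv})\geq\veps^2/(4k^2\sqrt n)$. By \eqref{eq:J2} with $j=j_0$, the intersection of this event with $\Omega_E$ has probability $O(n^{-2})$, uniformly in $\pi$. We conclude by a union bound, since $|\widehat G|\leq n$ and $\Omega_E$ holds w.h.p.
\end{proof}

\subsection{Decomposition of admissible representations}\label{subsec:split}

We first recall a model for induced representations. Let $I\subset J$, and let $\theta$ be a representation of $F_I$ on $\cH$. The cosets in $F_J/F_I$ are represented by the set $T_I$ of reduced words of $F_J$ which do not end with a letter of $I$ or its inverse. The representation $\Ind_I^J\theta$ acts on $\ell^2(T_I)\otimes\cH$. A letter or inverse letter $e$ acts by
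\begin{equation}\label{eq:ind}
e\cdot(1_u\otimes\xi)=
\begin{cases}
1_u\otimes\theta(e)\xi&\hbox{if $u=1$ and $e\in F_I$},\\
1_{eu}\otimes\xi&\hbox{otherwise}.
\end{cases}
\end{equation}
We call the copy of $\cH$ indexed by $u=1$ the \emph{root}.

\begin{proposition}\label{prop:split}
Let $J\subset E$ be non-empty and $m\geq1$. Every $(m+1)$-admissible representation $\theta$ of $F_J$ is equivalent to
$$
\theta_*\oplus\bigoplus_{s\in J}\Ind_{J\setminus\{s\}}^J\theta_s,
$$
where, for every $s\in J$, $\theta_s$ is an $(m+1)$-admissible representation of $F_{J\setminus\{s\}}$, and the restriction of $\theta_*$ to $F_{J\setminus\{s\}}$ is $m$-admissible. Some summands may be zero.
\end{proposition}

\begin{proof}
Let $\cH$ be the space of $\theta$. Fix $s\in J$, set $I=J\setminus\{s\}$, and let $\cK$ be the closed span of $\theta(\cJ_m(I))\cH$. It is invariant under $F_I$, and the representation $\theta_s$ of $F_I$ on $\cK$ is $(m+1)$-admissible. If $x,y\in\cJ_m(I)$ and $w\in F_J\setminus F_I$, Proposition \ref{prop:ideal} gives, for all $\xi,\zeta\in\cH$,
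$$
\langle\theta(w)\theta(y)\xi,\theta(x)\zeta\rangle=\langle\theta(x^*wy)\xi,\zeta\rangle=0 .
$$
The spaces $\theta(u)\cK$, $u\in T_I$, are therefore pairwise orthogonal. Their closed sum $\cH_s$ is invariant under $F_J$ and carries $\Ind_I^J\theta_s$.

For $x\in\cJ_m(I)$, the operator $\theta(x)$ maps $\cH_s^\perp$ into itself and also into $\cK$. So it vanishes on $\cH_s^\perp$. We now repeat the construction inside $\cH_s^\perp$ with another letter, and so on. The subspace left at the end carries $\theta_*$.
\end{proof}

\subsection{Operator norm in admissible representations}\label{subsec:norm}

For the rest of this section, $E=[r]$, $\Delta=d=2r$, $\cW$ is the set of all non-trivial cyclically reduced words, and
\begin{equation}\label{eq:alpha}
\alpha=\frac{\delta}{2d\log d}.
\end{equation}
For $k\geq1$, we set
$$
\sigma_k=\sqrt{2k-1},\qquad b_k(z)=z+\frac{\sigma_k^2}{z}.
$$
This is the change of variable between non-backtracking and adjacency eigenvalues in degree $2k$. The function $b_k$ increases on $[\sigma_k,\infty)$, starting from $2\sigma_k$. The variable $z$ is convenient because induction does not increase it.

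\begin{lemma}\label{le:induce}
Let $|J|=k\geq2$, $I=J\setminus\{s\}$ with $s\in J$, and $z>0$. If a representation $\theta$ of $F_I$ satisfies $\|\theta(A_I)\|\leq b_{k-1}(z)$, then $\|(\Ind_I^J\theta)(A_J)\|\leq b_k(z)$.
\end{lemma}

\begin{proof}
The set $T_I$ is a rooted tree, in which the parent $u^-$ of $u\neq1$ is obtained by deleting the first letter. The root has $2$ children and the other vertices have $2k-1$. For $f=\sum_u1_u\otimes f_u$, \eqref{eq:ind} gives
\begin{align*}
|\langle(\Ind_I^J\theta)(A_J)f,f\rangle|&\leq b_{k-1}(z)\|f_1\|^2+2\sum_{u\neq1}\|f_u\|\|f_{u^-}\|\\
&\leq b_{k-1}(z)\|f_1\|^2+\sum_{u\neq1}\bigl(z\|f_u\|^2+z^{-1}\|f_{u^-}\|^2\bigr).
\end{align*}
Since $b_{k-1}(z)+2/z=b_k(z)$, the last expression equals $b_k(z)\|f\|^2$.
\end{proof}

\begin{proposition}\label{prop:norm}
Let $m\geq1$ and $J\subset E$ with $|J|=k\geq1$. Every $m$-admissible representation $\theta$ of $F_J$ satisfies
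$$
\|\theta(A_J)\|\leq b_k(z_{k,m}),\qquad\hbox{where}\quad z_{k,m}=(\sigma_k+6\sqrt m)\vee(12m).
$$
\end{proposition}

\begin{proof}
We write $\sigma=\sigma_k$. We argue by induction on $m$ and, for each $m$, by induction on $k$.

\emph{Step 1: the case $m=1$.} Let $b=b_k(z_{k,1})$. Since $1\leq\sigma^2\leq d$,
$$
\frac b{2\sigma}\geq\frac{b_k(\sigma+6)}{2\sigma}=1+\frac{18}{\sigma(\sigma+6)}\geq1+\frac2d\geq e^{1/d}.
$$
Let $x=(|A_J|-b)_+\in C^*(F_J)$. As $L$ is even and $\|A_J\|\leq d$, we have $x^2\leq d^2(A_J/b)^L$. Expand $A_J^L$ as a sum of at most $d^L$ words. By Kesten's bound \cite{Ke}, at most $(2\sigma)^L$ of them are trivial in $F_J$. On $\Omega_J$, the others have non-central values in $G$. Using (F2), \eqref{eq:L} and \eqref{eq:alpha}, we find that, on $\Omega_J$,
$$
t_\pi(x)\leq d^2\bigl(e^{-L/d}+d^Ln^{-\kappa}\bigr)\leq Cn^{-\alpha}.
$$
Hence $x\in\cJ_1(J)$. It follows that $\theta(x)=0$, that is, $\|\theta(A_J)\|\leq b$.

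\emph{Step 2: from $m$ to $m+1$.} Let $\theta$ be $(m+1)$-admissible, and set $z=z_{k,m}$ and $z'=z_{k,m+1}$. If $\sigma^2\leq z'$, then
$$
b_k(z')-2k=(z'-1)(z'-\sigma^2)/z'\geq0
$$
and the trivial bound $2k$ suffices. We now assume that $\sigma^2>z'$, so that $k\geq2$. We decompose $\theta$ as in Proposition \ref{prop:split}.

By induction on $k$, $\|\theta_s(A_{J\setminus\{s\}})\|\leq b_{k-1}(z_{k-1,m+1})\leq b_{k-1}(z')$. By Lemma \ref{le:induce}, the norm of $A_J$ on each induced summand is at most $b_k(z')$.

By induction on $m$, $\|\theta_*(A_{J\setminus\{s\}})\|\leq b_{k-1}(z_{k-1,m})\leq b_{k-1}(z)$ for every $s\in J$. Since $\sum_sA_{J\setminus\{s\}}=(k-1)A_J$ and $k-1\geq\sigma^2/3$,
$$
\|\theta_*(A_J)\|\leq\frac k{k-1}\,b_{k-1}(z)=b_k(z)+\frac{z-1/z}{k-1}\leq b_k(z)+\frac{3z}{\sigma^2}.
$$
We have $b_k(z')-b_k(z)=(z'-z)(1-\sigma^2/(zz'))$ and $z\geq\sigma$. It is thus enough to prove that
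\begin{equation}\label{eq:gain}
(z'-z)\Bigl(1-\frac\sigma{z'}\Bigr)\geq\frac{3z}{\sigma^2}.
\end{equation}

\emph{Step 3: proof of \eqref{eq:gain}.} Suppose first that $z=\sigma+6\sqrt m\geq12m$. Then $6\sqrt m\leq\sigma$. Hence $z\leq2\sigma$, and $z''=\sigma+6\sqrt{m+1}$ satisfies $z\leq z''\leq\min(z',3\sigma)$. The left-hand side of \eqref{eq:gain} is at least
$$
\frac{(z''-z)(z''-\sigma)}{z''}\geq\frac{36(\sqrt{m+1}-\sqrt m)\sqrt{m+1}}{3\sigma}\geq\frac6\sigma\geq\frac{3z}{\sigma^2}.
$$
Suppose next that $z=12m$. Then $z'-\sigma\geq z'-z\geq12$. If $z'\leq2\sigma$, the left-hand side is at least $72/\sigma$ and the right-hand side is at most $6/\sigma$. If $z'>2\sigma$, the left-hand side is at least $6$, and the right-hand side is at most $3$ because $z<\sigma^2$.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:main}}\label{subsec:end}

By \eqref{eq:M} and \eqref{eq:alpha}, $M\leq c_1\log d$, where $c_1$ depends only on $R$. If $\sqrt{d-1}<12M$, then $d$ is bounded in terms of $R$, and the theorem is trivial for $c$ large enough. Otherwise $z_{r,M}=\sigma_r+6\sqrt M$ with $\sigma_r=\sqrt{d-1}$, and
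$$
b_r(z_{r,M})=2\sigma_r+\frac{(z_{r,M}-\sigma_r)^2}{z_{r,M}}\leq2\sqrt{d-1}+\frac{36M}{\sqrt{d-1}}.
$$
We apply Proposition \ref{prop:norm} with $J=E$ and $m=M$, and then Lemma \ref{le:transfer} with $A=A_E$ and $\veps=1/\sqrt{d-1}$. By \eqref{eq:PW}, w.h.p.
$$
\mu_2\vee|\mu_n|\leq2\sqrt{d-1}+\frac{36c_1\log d+1}{\sqrt{d-1}}.
$$
This proves Theorem \ref{th:main}. \qed

\begin{remark}\label{rk:limit}
For $(d-1)^{-1/2}<t<(d-3)^{-1/2}$, consider the representation of $F_E$ attached to Haagerup's positive definite function $w\mapsto t^{|w|}$ \cite{Ha}. The norm of $A_E$ in it exceeds $2\sqrt{d-1}$, but its restriction to each $F_{E\setminus\{s\}}$ is weakly contained in the regular representation. Proposition \ref{prop:split} cannot exclude such a representation. Removing the error term for fixed $d$ will require another idea.
\end{remark}

\section{New eigenvalues of random $G$-lifts}\label{sec:lifts}

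Let $H=(V,E)$ be a finite connected multigraph which is not a tree. We denote by $\Delta$ its maximal degree, by $\gamma$ its girth, and by $\rho$ the spectral radius of the adjacency operator of its universal covering tree. A loop counts twice in the degree and is a cycle of length $1$. We have $\sqrt\Delta\leq\rho\leq\Delta$. We orient each edge $e$ arbitrarily, from $o(e)$ to $t(e)$.

\begin{definition}
Let $(g_e)_{e\in E}$ be independent and uniform in $G$. The \emph{random $G$-lift} of $H$ is the multigraph on $V\times G$ with an edge between $(o(e),x)$ and $(t(e),xg_e)$ for each $e\in E$ and $x\in G$.
\end{definition}

The group $G$ acts freely on the lift by left multiplication, with quotient $H$. A Cayley graph is a $G$-lift of a bouquet of loops. The functions which are constant on each fiber carry the spectrum of $H$. The eigenvalues on their orthogonal complement are called \emph{new}, and we write $\lambda$ for the largest of their absolute values.

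For lifts defined by uniform permutations, Bordenave and Collins \cite{BC} proved that the new eigenvalues are at most $\rho+o(1)$ in absolute value; see \cite{FK,Bo} for regular $H$. For normal coverings, the bounds of \cite{ACKM} concern cyclic groups whose order is limited in terms of $|V|$. In the next theorem, $H$ is fixed and the group is arbitrarily large.

\begin{theorem}\label{th:lift}
For every $R\geq1$ there exists $c>0$ such that, for every $H$ as above, the random $G$-lift of $H$ with $G\in\cG_R$ satisfies
$$
\lim_{|G|\to\infty}\dP\left(\lambda\geq\rho+c\,\frac{\Delta\log(\Delta+\gamma)}{\Delta+\gamma}\right)=0 .
$$
\end{theorem}

The ratio of the error term to $\rho$ is at most $c\log(\Delta+\gamma)/\sqrt{\Delta+\gamma}$. It is small as soon as either the degree or the girth of $H$ is large. This gives nearly Ramanujan graphs with large symmetry groups in all degrees.

\begin{corollary}
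For every $d\geq3$, $\veps>0$ and $R\geq1$, there exists $k$ with the following property. Every large enough $G\in\cG_R$ acts freely, with $k$ vertex orbits, on a connected $d$-regular graph whose eigenvalues other than $d$ have absolute value at most $2\sqrt{d-1}+\veps$.
\end{corollary}

\begin{proof}
Choose $\gamma_0$ such that the error term of Theorem \ref{th:lift} is at most $\veps$ for $\Delta=d$ and $\gamma\geq\gamma_0$; we may assume that $2\sqrt{d-1}+\veps<d$. A large random $d$-regular graph has girth at least $\gamma_0$ with probability bounded away from $0$ \cite{Bol}. By Friedman's theorem, some such graph $H$ has all its non-trivial eigenvalues bounded by $2\sqrt{d-1}+\veps$ in absolute value. We take a random $G$-lift of $H$.
\end{proof}

\section{Proof of Theorem \ref{th:lift}}\label{sec:prooflifts}

We use \S\S\ref{subsec:words}--\ref{subsec:split} with the edge set $E$ as the alphabet. Only \S\ref{subsec:norm} has to be changed. A walk in $H$ spells a word in $F_E$, where an edge crossed backwards is read as an inverse letter. Let $\cW$ be the set of non-trivial cyclically reduced words spelled by closed walks. It has at most $|V|\Delta^\ell$ elements of length $\ell$. We set
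$$
\eta=\frac1{\Delta+\gamma},\qquad b=(1+\eta)\rho,\qquad\alpha=\frac{\delta\eta}{4\log\Delta}.
$$
Let $a_e$ be the $V\times V$ matrix unit in position $(o(e),t(e))$. As in \eqref{eq:PW},
\begin{equation}\label{eq:PWlift}
\lambda=\max_{\pi\in\widehat G}\|\pi_g(A)\|,\qquad\hbox{where}\quad A=\sum_{e\in E}(a_e\otimes e+a_e^*\otimes e^{-1}).
\end{equation}
In any representation, $A$ and its partial sums over subsets of $E$ have norm at most $\Delta$. For $J\subset E$ and a representation $\theta$ of $F_J$, the role of the variable $z$ will be played by
$$
\Lambda(\theta)=\|(\Ind_J^E\theta)(A)\|.
$$

\subsection{Two initial estimates}

\begin{lemma}\label{le:forest}
If the edges of $J$ form a forest, then $\Lambda(\theta)\leq\rho$ for every representation $\theta$ of $F_J$.
\end{lemma}

\begin{proof}
By \eqref{eq:ind}, $(\Ind_J^E\theta)(A)$ is the adjacency operator, with unitary edge weights, of the covering of $H$ defined by the action on $F_E/F_J$. A cycle in this covering would give a word of $\cW$ which is conjugate to an element of $F_J$. Being cyclically reduced, this word would use only edges of $J$, which is impossible. So each component of the covering is the universal covering tree. On a tree, the weights can be removed by a unitary change of basis at each vertex.
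\end{proof}

\begin{lemma}\label{le:base}
If $\theta$ is a $1$-admissible representation of $F_J$, then $\Lambda(\theta)\leq b$.
\end{lemma}

\begin{proof}
Let $\Phi:C^*(F_E)\to C^*(F_J)$ be the positive linear map which fixes the elements of $F_J$ and sends the other elements of $F_E$ to $0$. It is obtained by inducing a faithful representation of $C^*(F_J)$ and compressing to the root. With $\Theta=\Ind_J^E\theta$, the compression of $\Theta(y)$ to the root is $\theta(\Phi(y))$ for every $y\in C^*(F_E)$.

Set $x=(|A|-b)_+$ and $y=\sum_{v,v'}x_{v'v}^*x_{v'v}=\sum_v(x^2)_{vv}$. For $u\in F_E$, let $y_u=\Phi(u^{-1}yu)$. Since $x^2\leq\Delta^2(A/b)^L$,
$$
0\leq y_u\leq\Delta^2b^{-L}\sum_p\Phi(u^{-1}pu),
$$
where $p$ runs over the closed walks of length $L$ in $H$, viewed as words. There are at most $|V|\Delta^L$ such walks. At most $|V|\rho^L$ of them are trivial in $F_E$, since these lift to closed walks in the universal cover. If $p\neq1$ and $u^{-1}pu\in F_J$, the cyclic reduction of $p$ lies in $\cW\cap F_J$, so $p(g)\notin Z(G)$ on $\Omega_J$. By (F2) and \eqref{eq:L}, on $\Omega_J$,
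$$
t_\pi(y_u^{1/2})=\tau(\pi_g(y_u))\leq\Delta^2|V|\bigl(e^{-\eta L/2}+\Delta^Ln^{-\kappa}\bigr)\leq Cn^{-\alpha}.
$$
Thus $y_u^{1/2}\in\cJ_1(J)$ and $\theta(y_u)=0$. This means that the positive operator $\Theta(y)$ vanishes on the translate of the root by $u$. These translates span the space, so $\Theta(y)=0$. Hence $\Theta(x)=0$.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:lift}}

We claim that, for all $m\geq1$ and $J\subset E$, every $m$-admissible representation $\theta$ of $F_J$ satisfies
\begin{equation}\label{eq:claim}
\Lambda(\theta)\leq\Lambda_m:=b+3(m-1)\Delta\eta .
\end{equation}
The case $m=1$ is Lemma \ref{le:base}. We assume the claim for $m$ and prove it for $m+1$ by induction on $|J|$. By Lemma \ref{le:forest}, we may suppose that $J$ contains a cycle, so that $|J|\geq\gamma$. We decompose $\theta$ as in Proposition \ref{prop:split}. By transitivity of induction, the summands indexed by $s\in J$ satisfy
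$$
\Lambda(\Ind_{J\setminus\{s\}}^J\theta_s)=\Lambda(\theta_s)\leq\Lambda_{m+1}.
$$

It remains to treat $\theta_*$, which acts on a space $\cH$. Let $X=(\Ind_J^E\theta_*)(A)$, an operator on $\dC^V\otimes\ell^2(T_J)\otimes\cH$. For $s\in J$, let $B_s$ be the operator equal to $a_s\otimes\theta_*(s)+a_s^*\otimes\theta_*(s)^*$ on the root and to $0$ elsewhere. Let $I=J\setminus\{s\}$, so that $T_J\subset T_I$. In the representation $\Ind_I^E(\theta_*|_{F_I})$, the letters $s^{\pm1}$ send the root to the copies of $\cH$ indexed by $s^{\pm1}\notin T_J$. All other moves from $T_J$ in \eqref{eq:ind} are the same as in $\Ind_J^E\theta_*$. Therefore $X-B_s$ is a compression of $\Ind_I^E(\theta_*|_{F_I})(A)$. Since $\theta_*|_{F_I}$ is $m$-admissible, $\|X-B_s\|\leq\Lambda_m$. Averaging over $s\in J$, we get
$$
\|X\|\leq\Lambda_m+\frac1{|J|}\Bigl\|\sum_{s\in J}B_s\Bigr\|\leq\Lambda_m+\min\Bigl(2,\frac\Delta\gamma\Bigr)\leq\Lambda_m+3\Delta\eta .
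$$
This proves \eqref{eq:claim}.

We finally take $J=E$ and $m=M$. We have $\Lambda_M\leq\rho+3M\Delta\eta$ and, by \eqref{eq:M}, $M\leq c_2\log(\Delta+\gamma)$ with $c_2$ depending only on $R$. Theorem \ref{th:lift} follows from \eqref{eq:PWlift} and Lemma \ref{le:transfer}, applied with $\veps=\Delta\eta$. \qed

\end{document}
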